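\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cmin}{c_{\min}}
\newcommand{\cmax}{c_{\max}}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Large time behavior for the variational wave equation]{Large time behavior and the Hunter--Saxton limit for weak solutions of the nonlinear variational wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy solutions of the nonlinear variational wave equation for large times, without smallness assumptions and allowing for loss of energy at wave breaking. For a periodic wave speed $c$, all the remaining energy is shown to travel asymptotically with speeds that are critical values of $c$. In a nematic liquid crystal, a localized disturbance of a state where $c$ is not maximal splits into two parts with explicit energies, both moving with the least possible speed. Conservative solutions arising from compactly supported disturbances of a noncritical state develop a universal self-similar front with infinitely many cusps. Furthermore, we prove that the conservative two-component Hunter--Saxton system describes waves of amplitude $\epsilon$ through wave breaking, on the optimal range of times $t=o(\epsilon^{-2})$.
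\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the behavior, as $t\to\infty$, of finite energy solutions of the nonlinear variational wave (NVW) equation on the line,
\begin{equation}\label{nvw}
u_{tt}-c(u)\big(c(u)u_x\big)_x=0 .
\end{equation}
Saxton \cite{S} proposed it as a model for planar director fields in a nematic liquid crystal. There $u$ is the angle of the director and
\begin{equation}\label{nematic}
c(u)^2=k_1\sin^2u+k_3\cos^2u,\qquad k_1,k_3>0,\quad k_1\neq k_3 .
\end{equation}
Hunter and Saxton \cite{HS} considered weak waves running into a constant state $\bar u$,
\begin{equation}\label{ansatz}
u(x,t)\approx\bar u+\frac{\epsilon}{c'(\bar u)}\,w\big(x-c(\bar u)t,\epsilon t\big).
\end{equation}
A formal expansion led them to the case $\rho=0$ of what is now called the two-component Hunter--Saxton (2HS) system,
\begin{equation}\label{2hs}
w_\tau+ww_x=-\frac12\int_x^\infty\big(w_x^2+\rho^2\big)\,dz,\qquad \rho_\tau+(w\rho)_x=0 .
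\end{equation}
A formal derivation of the full system from a model with a variable order parameter is given in \cite{AN}.

Solutions of both equations break in finite time \cite{GHZ96,HS}. The derivatives blow up, energy may concentrate, and the continuation depends on what is done with this energy. For \eqref{2hs} the possibilities are well understood. One can discard the concentrated energy \cite{BC,D}, keep it \cite{GH,HZ,N}, or, as in the work of Grunert and Nordli \cite{GN} from which we start, remove a fraction $\alpha$ of it. The large time behavior is known as well. For constant $\alpha$, solutions approach the wave of the following example \cite{GL,GLW,HZ}.

\begin{example}\label{ex:kink}
For $\Lambda>0$ let $\rho=0$ and
\begin{equation*}
w(x,\tau)=\begin{cases}-\frac12\Lambda\tau,& x\leq-\frac14\Lambda\tau^2,\\ 2x/\tau,&-\frac14\Lambda\tau^2\leq x\leq0,\\ 0,&0\leq x.\end{cases}
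\end{equation*}
This kink wave solves \eqref{2hs} and has energy $\Lambda$. When it is inserted into \eqref{ansatz}, its amplitude reaches order one at times of order $\epsilon^{-2}$, and its rear end eventually moves faster than any signal in \eqref{nvw}.
\end{example}

Thus the large time theory of \eqref{2hs} cannot tell what finally happens in the liquid crystal, and two questions arise. Does \eqref{2hs} describe \eqref{nvw} after wave breaking, and if so, for how long? And what comes afterwards? For \eqref{nvw}, global conservative solutions have been constructed in \cite{BZ,HR}. Their uniqueness and their stability on bounded time intervals are the subject of \cite{BCZ} and \cite{BCh}. Dissipative solutions for monotone $c$ are studied in \cite{BH,ZZ}. We are not aware of any description of the large time behavior of general solutions for nonconstant $c$, nor of a proof of \eqref{ansatz} beyond wave breaking. Here we address both questions.

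Our main result, Theorem~\ref{thm:main}, says that the distribution of energy in the variable $x/t$ converges as $t\to\infty$. For periodic $c$, the limit is carried by the velocities
\begin{equation*}
\pm c(u_c)\qquad\text{with}\qquad c'(u_c)=0 .
\end{equation*}
This holds for all data of finite energy. In the spirit of \cite{GN}, no particular continuation past wave breaking is singled out. We only require that no energy is created and that the total defect in the balance of momentum is finite.

For \eqref{nematic} the limit can be computed, see Theorem~\ref{thm:nematic}. Consider for instance a conservative solution with energy $E$ and momentum $M=-\int u_tu_x\,dx$, which starts as a localized disturbance of a state $\bar u$ with $c(\bar u)<\cmax$. Then the limiting distribution is
\begin{equation}\label{intro:split}
\tfrac12(E-\cmin M)\,\delta_{-\cmin}+\tfrac12(E+\cmin M)\,\delta_{\cmin}.
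\end{equation}
The linear speed $c(\bar u)$ does not appear. In particular, if $c'(\bar u)\neq0$, then no such solution, however small, scatters to a linear wave. An arbitrarily weak wave moving to the right eventually sends the fraction $\frac12(1-\cmin/c(\bar u))$ of its energy to the left.

The proof uses the cumulative energy as a label $\xi$, as is done for the Hunter--Saxton equation in \cite{CGH}. As in \cite{GN}, the energy measure $\mu$ is accompanied by a measure $\nu\geq\mu$ which remembers what has been lost. Let $y(\xi,t)$ be the position of the label $\xi$, and let $k(\xi,t)$ be the momentum to its left. For smooth solutions one has
\begin{equation}\label{intro:area}
y_tk_\xi-y_\xi k_t=1,\qquad y_t=c(u)^2k_\xi,\qquad y_\xi\geq0,\qquad k_t\leq0 .
\end{equation}
The last inequality is a pointwise form of the decay of the interaction potentials in \cite{Bony,BZ}. In Section~\ref{sec:coordinates} we establish a version of \eqref{intro:area} for weak solutions.

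Being monotone, $k$ has a limit, and the weak continuity of Jacobians \cite{T} then gives every label an asymptotic velocity. The main difficulty is that this velocity could be an average over infinitely many changes of direction. In Section~\ref{sec:lagrange} we exclude this by following the sign of a difference quotient continuously from the largest scale down to zero. The idea is related to arguments for incompatible sets of gradients \cite{BJ,K}. A virial identity then forces $c'(u)$ to vanish where the energy is. In Section~\ref{sec:euler} we return to Eulerian coordinates.

In Section~\ref{sec:front} we turn to $u$ itself. For \eqref{nematic} and $c'(\bar u)\neq0$, every nontrivial compactly supported disturbance of $\bar u$ gives a conservative solution with
\begin{equation*}
u(zt,t)\to\Phi(|z|)\qquad\text{for }|z|>\cmin .
\end{equation*}
The profile $\Phi$ depends only on $c$ and $\bar u$. It starts like the kink wave, and then oscillates, through infinitely many cusps, towards a minimizer of $c$. We do not determine the pointwise behavior of $u$ in the inner region $|z|<\cmin$, which asymptotically carries no energy.

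Finally, in Section~\ref{sec:hs} we prove \eqref{ansatz} for conservative solutions and $t=o(\epsilon^{-2})$, with $w$ the conservative solution of \eqref{2hs}. The examples in the appendix show the role of the assumptions.

\section{Solutions in Eulerian and Lagrangian coordinates}\label{sec:coordinates}

Throughout, $c\in C^2(\R)$ has bounded first and second derivatives, and
\begin{equation*}
0<\cmin=\inf c\leq\sup c=\cmax<\infty .
\end{equation*}
We often write $c$ for $c(u)$, and we set $R=u_t+cu_x$ and $S=u_t-cu_x$. Weak convergence of finite measures is understood against bounded continuous functions.

\begin{definition}[Eulerian coordinates]\label{def:sol}
Let $u\in C(\R\times[0,\infty))\cap H^1_{\rm loc}(\R\times(0,\infty))$. Let $\mu^\pm(t)$, $t\geq0$, be positive measures on $\R$ with uniformly bounded mass, which are weakly right continuous in $t$. Introduce the energy, the momentum, and the energy flux by
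\begin{equation*}
\mu=\mu^++\mu^-,\qquad m=\frac{\mu^+-\mu^-}{c(u)},\qquad f=c(u)(\mu^+-\mu^-).
\end{equation*}
We call $(u,\mu^+,\mu^-)$ an admissible solution if $\mu^+(t)\geq\frac14S^2dx$ and $\mu^-(t)\geq\frac14R^2dx$ for almost every $t$, and if, in the sense of distributions,
\begin{subequations}
\begin{align}
u_{tt}-(c^2u_x)_x&=-\frac{c'}{c}\Big(\mu-\frac12RS\Big),\label{eq:u}\\
\mu_t+f_x&=-D,\label{eq:energy}\\
m_t+\mu_x&=-D',\label{eq:momentum}
\end{align}
\end{subequations}
where $D\geq0$ and $D'$ are finite measures on $\R\times(0,\infty)$. The solution is called conservative if $D=D'=0$.
\end{definition}

If $\mu=\frac12(u_t^2+c^2u_x^2)\,dx$, then \eqref{eq:u} is \eqref{nvw}. Holden and Raynaud \cite{HR}, extending \cite{BZ}, associate a global weak solution of \eqref{nvw} to all data with $u_0-\bar u\in H^1(\R)$, $\mu^+_{0,ac}=\frac14S_0^2dx$, and $\mu^-_{0,ac}=\frac14R_0^2dx$. They show that these relations persist, that \eqref{eq:energy} and \eqref{eq:momentum} hold with $D=D'=0$, and that for almost every $t$ the singular parts of $\mu^\pm(t)$ are concentrated where $c'(u)=0$. Their solutions are therefore conservative in our sense.

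The definition also covers the two-component system of \cite{GR},
\begin{equation*}
u_{tt}-c(cu_x)_x=-\tfrac14c'(\rho_+^2+\rho_-^2),\qquad(\rho_\pm)_t\pm(c\rho_\pm)_x=0,
\end{equation*}
for which $\mu^+=\frac14(S^2+c\rho_+^2)dx$ and $\mu^-=\frac14(R^2+c\rho_-^2)dx$. The measures $D$ and $D'$ allow for the removal of energy together with the momentum it carries, see Example~\ref{ex:alpha}.

We fix an admissible solution with $E=\mu(0)(\R)>0$. Note that
\begin{equation}\label{grad}
u_t^2\,dx\leq2\mu(t)\quad\text{for a.e. }t,\qquad c^2u_x^2\,dx\leq2\mu(t)\quad\text{for all }t,
\end{equation}
where the second bound extends to all $t$ by right continuity. For the same reason, \eqref{eq:energy} and \eqref{eq:momentum} may be integrated over any interval $(t_0,t_1]$ against bounded $C^1$ functions of $x$ with bounded derivative. We leave the lost energy at the place where it was lost, and define
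\begin{equation*}
\nu(t)=\mu(t)+D(\,\cdot\times(0,t]),\qquad\Gamma(t)=|D'|(\R\times(t,\infty)).
\end{equation*}
Then $\nu_t+f_x=0$ and $\nu(t)(\R)=E$.

\begin{definition}[Lagrangian coordinates]
For $\xi\in(0,E)$ let
\begin{gather*}
y(\xi,t)=\sup\{x\mid\nu(t)((-\infty,x))<\xi\},\qquad U=u\circ y,\qquad\kappa^\pm=\frac{d\mu^\pm}{d\nu}\circ y,\\
\kappa=\kappa^++\kappa^-,\qquad p=c(U)(\kappa^+-\kappa^-),\qquad q=\frac{\kappa^+-\kappa^-}{c(U)},\\
k(\xi,t)=\int_0^\xi q(\eta,t)\,d\eta,\qquad K(\xi,t)=k(\xi,t)+2\Gamma(t).
\end{gather*}
\end{definition}

The function $y(\cdot,t)$ is nondecreasing and left continuous. It pushes $d\xi$, $\kappa\,d\xi$, $p\,d\xi$, and $q\,d\xi$ forward to $\nu$, $\mu$, $f$, and $m$, respectively. Moreover,
\begin{equation}\label{algebra}
p=c(U)^2q,\qquad0\leq pq\leq\kappa^2\leq1,\qquad|p|\leq\kappa c(U),\qquad|q|\leq\kappa/\cmin .
\end{equation}
For conservative solutions $\kappa=1$ and $K=k$. The next lemma is the weak form of \eqref{intro:area}.

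\begin{lemma}\label{lem:lagrange}
The following statements hold.
\begin{itemize}
\item[(i)] For every $\xi$ the function $y(\xi,\cdot)$ is Lipschitz continuous with $|y_t|\leq c(U)$. Furthermore, $y_t=p$ almost everywhere.
\item[(ii)] For every $\xi$ the functions $k(\xi,\cdot)+\Gamma$ and $K(\xi,\cdot)$ are nonincreasing.
\item[(iii)] Let $Q=[\xi_0,\xi_1]\times[t_0,t_1]\subset(0,E)\times[0,\infty)$, and let $\Omega(Q)$ be the maximum of $K(\cdot,t_0)-K(\cdot,t_1)$ on $[\xi_0,\xi_1]$. Then, with $C$ depending only on $c$,
\begin{multline}\label{area}
\Big|\iint_Q\kappa\,d\xi dt-\int_{\xi_0}^{\xi_1}\big(y(\xi,t_1)-y(\xi,t_0)\big)q(\xi,t_0)\,d\xi\Big|\\
\leq C\,\Omega(Q)\big(t_1-t_0+y(\xi_1,t_0)-y(\xi_0,t_0)\big).
\end{multline}
\end{itemize}
\end{lemma}

\begin{proof}
A subscript $\delta$ on a measure denotes convolution in $x$ with the Gaussian $g_\delta$ of width $\delta$. Let $y_\delta(\cdot,t)$ be the inverse of $x\mapsto\int_{-\infty}^x\nu_\delta$, and put
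\begin{equation*}
(\kappa_\delta,p_\delta,q_\delta)=\frac{(\mu_\delta,f_\delta,m_\delta)}{\nu_\delta}\circ y_\delta,\qquad k_\delta=\int_0^\xi q_\delta\,d\eta .
\end{equation*}
For fixed $t$ we have $y_\delta\to y$ at the continuity points of $y(\cdot,t)$. The maps $h\mapsto((h\nu)_\delta/\nu_\delta)\circ y_\delta$ are contractions from $L^1(\nu)$ to $L^1(0,E)$. If $h$ is bounded and Lipschitz, its image differs from $h\circ y_\delta$ by $O(\delta)$ in $L^1$, and hence tends to $h\circ y$. By density this convergence holds for all $h$. Thus, for every $t$,
\begin{equation*}
(\kappa_\delta,p_\delta,q_\delta)\to(\kappa,p,q)\ \text{ boundedly in }L^1(0,E),\qquad k_\delta\to k\ \text{ uniformly in }\xi.
\end{equation*}
The equation $\nu_t+f_x=0$ gives $y_{\delta,t}=p_\delta$. In the limit we obtain (i) for almost every $\xi$. The bound on $y_t$, in integrated form, extends to all $\xi$ by left continuity.

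Let $M_\delta(x,t)=\int_{-\infty}^xm_\delta$, so that $k_\delta=M_\delta\circ y_\delta$. By \eqref{eq:momentum}, for all $x$ and all $t_0<t_1$,
\begin{equation}\label{Mt}
\Big|M_\delta(x,t_1)-M_\delta(x,t_0)+\int_{t_0}^{t_1}\mu_\delta(x,t)\,dt\Big|\leq\Gamma(t_0)-\Gamma(t_1).
\end{equation}
Applying this on finer and finer partitions of $[t_0,t_1]$, we find
\begin{equation}\label{kdelta}
\big[k_\delta(\xi,\cdot)+\Gamma\big]_{t_0}^{t_1}\leq\int_{t_0}^{t_1}\frac{m_\delta f_\delta-\mu_\delta\nu_\delta}{\nu_\delta}\circ y_\delta\,dt .
\end{equation}
Now $\nu_\delta\geq\mu_\delta$. Writing $c_z=c(u(z,t))$, we also have
\begin{equation*}
m_\delta f_\delta\leq(\mu/c)_\delta(c\mu)_\delta=\mu_\delta^2+\iint g_\delta(x-z)g_\delta(x-z')\frac{(c_z-c_{z'})^2}{2c_zc_{z'}}\,d\mu(z)d\mu(z').
\end{equation*}
By \eqref{grad}, $(c_z-c_{z'})^2\leq CE|z-z'|$. Since $d\xi=\nu_\delta dx$, the positive part of the right hand side of \eqref{kdelta} has $L^1(0,E)$-norm at most
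\begin{equation*}
CE\int_{t_0}^{t_1}\iint|z-z'|\,(g_\delta*g_\delta)(z-z')\,d\mu(z)d\mu(z')\,dt .
\end{equation*}
The integrand is bounded uniformly in $\delta$ and tends to zero at every point. Since $k$ is continuous in $\xi$, this proves (ii). It also follows that
\begin{equation}\label{osc}
\Gamma(t_0)-\Gamma(t_1)\leq\Omega(Q),\qquad|k(\xi,t)-k(\xi,t_0)|\leq\Omega(Q)\quad\text{on }Q.
\end{equation}

To prove (iii), let $\ell_\delta(t)=y_\delta(\xi_1,t)-y_\delta(\xi_0,t)$, so that $\ell_\delta(t)\leq\ell_\delta(t_0)+2\cmax(t-t_0)$. We compute the change of the integral of $M_\delta$ over $[y_\delta(\xi_0,t),y_\delta(\xi_1,t)]$ from \eqref{Mt}. This gives
\begin{equation*}
\iint_Q\kappa_\delta\,d\xi dt=-\Big[\int_{\xi_0}^{\xi_1}k_\delta y_{\delta,\xi}\,d\xi\Big]_{t_0}^{t_1}+\int_{t_0}^{t_1}\big[k_\delta y_{\delta,t}\big]_{\xi_0}^{\xi_1}\,dt,
\end{equation*}
up to an error of at most $\Omega(Q)\max\ell_\delta$. If $k_\delta(\xi,t)$ is replaced by $k_\delta(\xi,t_0)$, an integration by parts turns the right hand side into
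\begin{equation*}
\int_{\xi_0}^{\xi_1}\big(y_\delta(\xi,t_1)-y_\delta(\xi,t_0)\big)q_\delta(\xi,t_0)\,d\xi .
\end{equation*}
Since $y_{\delta,\xi}\geq0$, the replacement costs at most $e_\delta(t_1)\ell_\delta(t_1)+2\cmax\int_{t_0}^{t_1}e_\delta\,dt$, where $e_\delta(t)$ is the maximum of $|k_\delta(\cdot,t)-k_\delta(\cdot,t_0)|$ on $[\xi_0,\xi_1]$. Letting $\delta\to0$ and using \eqref{osc}, we obtain \eqref{area} when $\xi_0$ and $\xi_1$ are continuity points of $y(\cdot,t_0)$. The general case follows by left continuity.
\end{proof}

\begin{corollary}\label{cor:speed}
If $\mu(0)$ vanishes and $u(\cdot,0)=\bar u$ on $(x_0,\infty)$, then $\mu(t)$ vanishes and $u(\cdot,t)=\bar u$ on $(x_0+c(\bar u)t,\infty)$.
\end{corollary}

\begin{proof}
The function $y(E-,t)$ is finite and Lipschitz continuous. By \eqref{grad}, $u=\bar u$ to the right of its graph. Thus $U(\xi,t)\to\bar u$ as $\xi\to E$, and Lemma~\ref{lem:lagrange}~(i) gives $y(E-,t)\leq x_0+c(\bar u)t$.
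\end{proof}

\section{Large time behavior in Lagrangian coordinates}\label{sec:lagrange}

The functions $K(\cdot,t)$ are uniformly bounded, uniformly Lipschitz, and nonincreasing in $t$. Hence they have a limit $K_\infty$, and as $t\to\infty$,
\begin{equation}\label{omega}
\omega(t):=\|K(\cdot,t)-K_\infty\|_\infty\to0,\qquad q(\cdot,t)\overset{*}{\rightharpoonup}q_\infty:=K_\infty'\quad\text{in }L^\infty(0,E).
\end{equation}
We first show that almost every label has an asymptotic velocity.

\begin{proposition}\label{prop:velocity}
There is a nondecreasing function $v$ on $(0,E)$ such that $y(\xi,t)/t\to v(\xi)$ for almost every $\xi$. With $A=\{v\neq0\}$ one has $\kappa(\cdot,t)\to\mathbf 1_A$ in $L^1(0,E)$. Almost everywhere on $A$,
\begin{equation*}
vq_\infty=1\qquad\text{and}\qquad\cmin\leq|v|\leq\cmax .
\end{equation*}
\end{proposition}

\begin{proof}
Testing \eqref{eq:momentum} with a bounded nondecreasing function that equals $x$ on $[-L,L]$ yields
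\begin{equation}\label{localdecay}
\int_0^\infty\mu(t)([-L,L])\,dt\leq CL\,(E+\Gamma(0)).
\end{equation}
Since $|y_t|\leq\cmax\kappa$, almost every path $y(\xi,\cdot)$ has finite length inside each bounded interval. It therefore has a limit in $[-\infty,\infty]$. Let for the moment $A$ denote the set of labels for which this limit is infinite. For every $L$,
\begin{align*}
\int_A(1-\kappa)\,d\xi&\leq|\{\xi\in A\mid|y|\leq L\}|+D(\{|x|>L\}\times(0,\infty)),\\
\int_{A^c}\kappa\,d\xi&\leq|\{\xi\notin A\mid|y|>L\}|+\mu(t)([-L,L]).
\end{align*}
Thus the first integral tends to zero and, by \eqref{localdecay}, the second one has lower limit zero. As $\int\kappa\,d\xi=\mu(t)(\R)$ is monotone, we conclude that $\kappa\to\mathbf 1_A$ in $L^1$.

By Helly's theorem, every sequence $t_n\to\infty$ has a subsequence along which $y(\cdot,t_n)/t_n$ converges pointwise to a nondecreasing function $v$ with $|v|\leq\cmax$. Take $t_1=t_n$ in \eqref{area}, divide by $t_n$, and let $n\to\infty$. This gives
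\begin{equation*}
\Big|\int_{\xi_0}^{\xi_1}\big(\mathbf 1_A-v\,q(\cdot,t_0)\big)\,d\xi\Big|\leq C\omega(t_0).
\end{equation*}
Letting $t_0\to\infty$, we obtain $vq_\infty=\mathbf 1_A$ almost everywhere. Clearly $v=0$ almost everywhere outside $A$. Hence $v$ does not depend on the subsequence, except at its jumps. Finally, $|q_\infty|\leq1/\cmin$ implies $|v|\geq\cmin$ on $A$.
\end{proof}

We say that a function $F(\xi,t)$ tends to zero \emph{in the mean} on $B\subset(0,E)$ if
\begin{equation*}
\frac1T\int_T^{2T}\int_B|F|\,d\xi dt\to0\qquad\text{as }T\to\infty .
\end{equation*}
The next lemma is the central step. It shows that $v$ is the actual velocity of the label, and not merely an average.

\begin{lemma}\label{lem:strong}
One has $p\to v$, $q\to1/v$, and $c(U)\to|v|$ in the mean on $A$.
\end{lemma}

\begin{proof}
By the symmetry $x\mapsto-x$, it suffices to consider a compact interval $I$ in the interior of $\{v>0\}$. Fix a small $\epsilon>0$, and let $n$ be so large that $I'=I+[0,1/n]$ still lies in this interior. For large $T$ put $N=nT$. To $(\xi,t)\in I\times[T,2T]$ we attach the rectangles
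\begin{equation*}
Q_r=[\xi,\xi+r]\times[t,t+Nr]\subset I'\times[T,3T],\qquad0<r\leq1/n .
\end{equation*}
On $I'\times[T,3T]$ consider the positive measures
\begin{equation*}
\pi_1=(1-\kappa)\,d\xi dt,\qquad\pi_2=N^{-1}\partial_\xi y,\qquad\pi_3=-N\partial_tK .
\end{equation*}
As $T\to\infty$, the masses of $\pi_1$ and $\pi_3$ are $o(T)$, by Proposition~\ref{prop:velocity} and \eqref{omega}. The mass of $\pi_2$ is at most $CT/n$, since $|y|\leq CT$ on this set. Call $(\xi,t)$ good if
\begin{equation*}
(\pi_1+\pi_2+\pi_3)(Q_r)\leq\epsilon^2|Q_r|\qquad\text{for all }0<r\leq1/n .
\end{equation*}
The $Q_r$ become squares when time is divided by $N$. By the weak type maximal inequality, the points which are not good therefore form a set of measure at most $C\epsilon^{-2}T/n+o(T)$.

Let $(\xi,t)$ be good. The function $s\mapsto y(\xi+r,s)-y(\xi,s)$ is nonnegative and Lipschitz with constant $2\cmax$, and its average over $[t,t+Nr]$ is at most $\epsilon^2Nr$. Hence it is bounded by $C\epsilon Nr$ on this interval. Likewise, $\eta\mapsto K(\eta,t)-K(\eta,t+Nr)$ is nonnegative and Lipschitz with constant $2/\cmin$, and its average over $[\xi,\xi+r]$ is at most $\epsilon^2r$. Hence $\Omega(Q_r)\leq C\epsilon r$. Inserting both bounds into \eqref{area} and dividing by $|Q_r|=Nr^2$, we arrive at
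\begin{equation}\label{allscales}
\frac{y(\xi,t+Nr)-y(\xi,t)}{Nr}\cdot\frac{k(\xi+r,t)-k(\xi,t)}{r}\geq1-C\epsilon>0
\end{equation}
for all $0<r\leq1/n$, where $C$ depends only on $c$.

The first factor in \eqref{allscales} is continuous in $r$ and never vanishes, so it has a constant sign. At $r=1/n$ it equals $(y(\xi,t+T)-y(\xi,t))/T$. For almost every $\xi\in I$ this tends to $v(\xi)>0$, uniformly in $t\in[T,2T]$. After discarding another set of measure $o(T)$, we may thus let $r\to0$ and conclude that
\begin{equation*}
p(\xi,t)>0\qquad\text{and}\qquad pq(\xi,t)\geq1-C\epsilon .
\end{equation*}
Now let first $T\to\infty$, then $n\to\infty$, and finally $\epsilon\to0$. In view of \eqref{algebra}, it follows that $1-pq$, $|p|-p$, and $|q|-q$ tend to zero in the mean on $I$.

On the other hand, the averages of $p/v=y_t/v$ and of $vq$ over $I\times[T,2T]$ both tend to one, by Proposition~\ref{prop:velocity} and \eqref{omega}. Consequently,
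\begin{equation*}
\Big(\sqrt{|p|/v}-\sqrt{v|q|}\Big)^2=\frac{|p|}v+v|q|-2\sqrt{pq}
\end{equation*}
tends to zero in the mean on $I$. The product of the two square roots on the left tends to one, and hence so does each of them. Thus $p\to v$ and $q\to1/v$, and $p=c(U)^2q$ gives $c(U)\to v$.
\end{proof}

So far \eqref{eq:u} has not been used. It is this equation that selects the possible values of $v$.

\begin{lemma}\label{lem:virial}
One has $c'(U)\to0$ in the mean on $A$.
\end{lemma}

\begin{proof}
By Definition~\ref{def:sol}, for almost every $t$,
\begin{equation}\label{RS}
\int_\R|RS|\,dx\leq4\int_0^E\sqrt{\kappa^+\kappa^-}\,d\xi=2\int_0^E\sqrt{\kappa^2-pq}\,d\xi .
\end{equation}
The last integrand tends to zero in the mean. On $A$ this follows from Lemma~\ref{lem:strong}, and outside $A$ from Proposition~\ref{prop:velocity}.

Let $\chi(x,t)=\chi_0(x/T,t/T)$, where $0\leq\chi_0\in C_c^\infty(\R\times(\frac12,4))$ equals one on $[-3\cmax,3\cmax]\times[1,2]$. The function $\chi\,cc'(u)$ is continuous, has compact support, and belongs to $H^1$. Its mollifications converge uniformly and in $H^1$, so it is an admissible test function in \eqref{eq:u}. Since $RS=u_t^2-c^2u_x^2$, we get
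\begin{equation*}
\iint\chi\,c'^2\,d\mu\,dt=\iint\Big(\chi\big((cc')'+\tfrac12c'^2\big)RS+cc'\big(\chi_tu_t-c^2\chi_xu_x\big)\Big)\,dxdt .
\end{equation*}
The first term on the right is $o(T)$ by \eqref{RS}. The second is $O(\sqrt{ET})$ by \eqref{grad} and the Cauchy--Schwarz inequality. The left hand side equals $\iint\chi(y,t)c'(U)^2\kappa\,d\xi dt$. For each $\xi$ we have $\chi(y,t)=1$ on $[T,2T]$ once $T$ is large, and $\kappa\to1$ on $A$. This proves the claim.
\end{proof}

\section{Large time behavior in Eulerian coordinates}\label{sec:euler}

Introduce the closed set
\begin{equation*}
\Sigma=\{s\mid c(u_n)\to s\text{ and }c'(u_n)\to0\text{ for some sequence }u_n\in\R\}.
\end{equation*}
For periodic $c$ this is the set of critical values. One has $\Sigma=\{\cmin,\cmax\}$ for \eqref{nematic}, and also whenever $c'>0$ everywhere. By \eqref{eq:energy} and \eqref{eq:momentum}, the limits
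\begin{equation*}
E_\infty=\lim_{t\to\infty}\mu(t)(\R),\qquad M_\infty=\lim_{t\to\infty}m(t)(\R)
\end{equation*}
exist. For conservative solutions they equal the initial energy $E$ and the initial momentum $M$. We can now state the main result.

\begin{theorem}\label{thm:main}
To every admissible solution there exists a positive measure $\mu_\infty$, supported in $\Sigma\cup(-\Sigma)$, such that for all bounded continuous $h$,
\begin{equation}\label{main1}
\lim_{t\to\infty}\int h\Big(\frac xt\Big)d\mu(t)=\int h(z)\,d\mu_\infty,\qquad\lim_{t\to\infty}\int h\Big(\frac xt\Big)dm(t)=\int\frac{h(z)}z\,d\mu_\infty .
\end{equation}
Moreover, the average over $[T,2T]$ of
\begin{equation}\label{main2}
\int\min\Big\{1,|c'(u)|+\Big|c(u)-\frac{|x|}t\Big|\Big\}\,d\mu(t)+\mu^+(t)((-\infty,0])+\mu^-(t)([0,\infty))
\end{equation}
tends to zero as $T\to\infty$.
\end{theorem}

\begin{proof}
Let $\mu_\infty=v_\#(\mathbf 1_A\,d\xi)$. The integrals on the left in \eqref{main1} equal $\int h(y/t)\kappa\,d\xi$ and $\int h(y/t)q\,d\xi$. Thus \eqref{main1} follows from Proposition~\ref{prop:velocity} and \eqref{omega}, since $q\to0$ in $L^1(A^c)$.

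The distance from $(|v(\xi)|,0)$ to the range of $(c,c')$ is at most $|c(U)-|v||+|c'(U)|$ for every $t$. By Lemmas~\ref{lem:strong} and \ref{lem:virial} it vanishes almost everywhere on $A$, that is, $|v|\in\Sigma$ there. The same lemmas take care of the integral in \eqref{main2}. Finally, $\kappa^+-\kappa^-=p/c(U)$ tends in the mean on $A$ to the sign of $v$, which is eventually the sign of $y$. This gives the claim for the two remaining terms.
\end{proof}

For liquid crystals $\mu_\infty$ thus consists of at most four atoms. For localized data the two fast ones can be excluded, and the conservation laws then determine the other two.

\begin{theorem}\label{thm:nematic}
Let $c$ be given by \eqref{nematic}, and consider an admissible solution which satisfies one of the following conditions.
\begin{itemize}
\item[(a)] $u(\cdot,0)$ has limits $\bar u_\pm$ at $\pm\infty$ with $c(\bar u_\pm)<\cmax$, and
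\begin{equation*}
\liminf_{L\to\infty}L\,\mu(0)(\{|x|>L\})=0 .
\end{equation*}
\item[(b)] The solution is conservative, $\mu(0)$ has compact support, and $\mu(t)=\frac12(u_t^2+c^2u_x^2)\,dx$ for almost every $t$.
\end{itemize}
Then
\begin{equation}\label{split}
\mu_\infty=\tfrac12(E_\infty-\cmin M_\infty)\,\delta_{-\cmin}+\tfrac12(E_\infty+\cmin M_\infty)\,\delta_{\cmin},
\end{equation}
and \eqref{main2} tends to zero as $t\to\infty$, without averaging.
\end{theorem}

\begin{proof}
We first show that $\{v=\cmax\}$ is a null set.

Assume (a). Let $\eta_L=\mu(0)((L,\infty))+L^{-2}$ and $\xi_L=E-\eta_L$, and let $L\to\infty$ along a sequence for which $L\eta_L\to0$. Fix $n$ and put $b=L+\cmax nL$. For large $L$ and $t\leq nL$ we have $y(\xi_L,0)\leq L$ and $|y(\xi_L,t)|\leq b$, and the energy to the right of $y(\xi_L,t)$ is at most $\eta_L$. Denote by $a(t)$ the average of $u(\cdot,t)$ over $[b,2b]$. By \eqref{grad},
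\begin{equation*}
|U(\xi_L,t)-a(t)|+|a(t)-a(0)|\leq C\sqrt{b\,\eta_L}\to0,\qquad0\leq t\leq nL,
\end{equation*}
while $a(0)\to\bar u_+$. Lemma~\ref{lem:lagrange}~(i) now yields, for every fixed $\xi$,
\begin{equation*}
\frac{y(\xi,nL)}{nL}\leq\frac{y(\xi_L,nL)}{nL}\leq\frac1n+c(\bar u_+)+o(1).
\end{equation*}
Since $n$ is arbitrary, $v\leq c(\bar u_+)<\cmax$.

Assume (b), let $\mu(0)$ be supported in $(-\infty,x_0]$, and suppose that $v=\cmax$ on some interval $[\xi_1,E)$. For $\xi\geq\xi_1$ the quantity
\begin{equation*}
\int_\xi^E(1-\cmax q)\,d\eta=E-\xi-\cmax\big(M-k(\xi,t)\big)
\end{equation*}
is nonincreasing in $t$ and tends to zero, so it is nonnegative. In Eulerian terms,
\begin{equation*}
P(x,t):=(\mu-\cmax m)(t)((x,\infty))\geq0\qquad\text{for }x>y(\xi_1,t).
\end{equation*}
On the other hand, $P(x,0)=0$ for $x>x_0$, and
\begin{equation*}
P_t=f-\cmax\mu=-(\cmax-c)\mu^+-(\cmax+c)\mu^-\leq0 .
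\end{equation*}
Hence $P=0$ on the open set $O=\{x>\max(x_0,y(\xi_1,t))\}$, and so $c(u)=\cmax$ holds $\mu$-almost everywhere in $O$. The maximizers of $c$ are isolated, so $u_t=u_x=0$ almost everywhere on $\{c(u)=\cmax\}$. By (b), $\mu$ therefore vanishes in $O$. This is a contradiction, because for almost all large $t$ the section of $O$ contains the energy $E-\xi_1$.

By symmetry, $\{v=-\cmax\}$ is a null set as well. Thus $|v|=\cmin$ on $A$, and \eqref{split} follows from \eqref{main1} with $h=1$. Moreover, $|q|\leq1/\cmin=|q_\infty|$ on $A$, so the weak convergence in \eqref{omega} is convergence in $L^1(A)$. By the definition of $q$, this means that $c(U)\to\cmin$ and $\kappa^+-\kappa^-\to\operatorname{sign}v$ in $L^1(A)$, which proves the last claim.
\end{proof}

The decay condition in (a) holds, for instance, if $\int|x|\,d\mu(0)<\infty$. Condition (b) includes disturbances of a maximizer of $c$. There the assumption on $\mu(t)$ cannot be dropped, see Example~\ref{ex:atom}.

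\section{The universal front}\label{sec:front}

In this section $c$ is given by \eqref{nematic}, and $\bar u$ is a state with $\cmin<\bar c:=c(\bar u)<\cmax$. Let $u_*$ be the only minimizer of $c$ in the component of $\{c\leq\bar c\}$ that contains $\bar u$. A disturbance of $\bar u$ can spread with the speed $\bar c$, while its energy travels with the speed $\cmin$. We want to describe the region in between. The profile will be obtained from the initial value problem
\begin{equation}\label{ode}
(r\dot\varphi)^{\textstyle\cdot}+r\,cc'(\varphi)=0,\qquad\dot r=z:=\sqrt{\dot\varphi^2+c(\varphi)^2},\qquad(r,\varphi,\dot\varphi)(0)=(0,\bar u,0),
\end{equation}
where the dot denotes differentiation with respect to $\sigma\geq0$.

\begin{lemma}\label{lem:ode}
Problem \eqref{ode} has a unique global solution. The function $z$ decreases strictly from $\bar c$ to $\cmin$, $\varphi$ tends to $u_*$, and $\dot\varphi$ changes sign infinitely often.
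\end{lemma}

\begin{proof}
Since $r\geq\cmin\sigma$, the equation $\dot\varphi=-r^{-1}\int_0^\sigma r\,cc'(\varphi)$ is solved by a contraction for $\dot\varphi\in C([0,\sigma_0])$ if $\sigma_0$ is small. A direct computation gives $\dot z=-\dot\varphi^2/r$, so $z\leq\bar c$ and the solution is global. If $\dot\varphi$ and $\ddot\varphi$ vanished at the same $\sigma>0$, then $\varphi$ would be identically equal to a critical point of $c$, which contradicts $c'(\bar u)\neq0$. Hence the zeros of $\dot\varphi$ are simple and $z$ decreases strictly.

As $\int_0^\infty\dot\varphi^2/r\,d\sigma<\infty$ and $r\leq\bar c\sigma$, there are unit intervals tending to infinity on which $\int\dot\varphi^2\to0$. The first three derivatives of $\varphi$ are bounded for $\sigma\geq1$, so $\dot\varphi$, $\ddot\varphi$, and hence $c'(\varphi)$, tend to zero on these intervals. Thus the limit of $z$ is a critical value below $\cmax$, that is, $\cmin$. Since $c(\varphi)\leq z$, it follows that $\varphi\to u_*$. Finally, $\psi=\sqrt r(\varphi-u_*)$ satisfies $\ddot\psi+(cc''(u_*)+o(1))\psi=0$ with $c''(u_*)>0$, and it oscillates by Sturm's theorem.
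\end{proof}

\begin{definition}
Define the continuous function $\Phi:[\cmin,\infty)\to\R$ by $\Phi(\cmin)=u_*$, $\Phi(z(\sigma))=\varphi(\sigma)$ for $\sigma\geq0$, and $\Phi=\bar u$ on $[\bar c,\infty)$.
\end{definition}

Since $\Phi'=-r/\dot\varphi$, the profile has infinitely many cusps, which accumulate at $\cmin$. Furthermore $\Phi'(\bar c-)=2/c'(\bar u)$, in agreement with Example~\ref{ex:kink} and \eqref{ansatz}.

We recall how the solutions in \cite{HR} are defined. In the rest of this section $U$ denotes $u$ as a function of characteristic coordinates $(X,Y)$. There is a locally Lipschitz map $Z=(t,x,U,J)$ on $\R^2$ which solves
\begin{equation}\label{goursat}
\begin{aligned}
t_{XY}&=-\frac{c'}{2c}(U_Xt_Y+U_Yt_X),&U_{XY}&=\frac{c'}{2c^3}(x_XJ_Y+x_YJ_X)-\frac{c'}{2c}U_XU_Y,\\
x_{XY}&=\frac{c'}{2c}(U_Xx_Y+U_Yx_X),&J_{XY}&=\frac{c'}{2c}(U_XJ_Y+U_YJ_X),
\end{aligned}
\end{equation}
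and satisfies $x_X,x_Y,J_X,J_Y\geq0$ together with
\begin{equation}\label{constraints}
x_X=ct_X,\qquad x_Y=-ct_Y,\qquad2x_XJ_X=c^2U_X^2,\qquad2x_YJ_Y=c^2U_Y^2 .
\end{equation}
The map $(x,t)$ is onto $\R^2$, and at every point
\begin{equation}\label{represent}
u(x,t)=U,\qquad\mu(t)((x,\infty))\leq E-J\leq\mu(t)([x,\infty)).
\end{equation}
The initial data are prescribed on a nondecreasing curve, along which $2x_X+J_X=2x_Y+J_Y=1$. An atom of $\mu^+(0)$ corresponds to a vertical segment of this curve.

Both \eqref{goursat} and \eqref{constraints} are invariant under separate relabelings of $X$ and $Y$, under adding a constant to $J$, and under the scaling $(t,x,J)\mapsto(t/L,x/L,LJ)$. We need the following standard stability property.

\begin{lemma}\label{lem:stability}
Let $Z_n$ and $Z$ be Lipschitz solutions of \eqref{goursat} on a closed rectangle. If $Z_n\to Z$ in $W^{1,1}$ on two adjacent sides, then $Z_n\to Z$ uniformly. In particular, these two sides determine the solution.
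\end{lemma}

\begin{proof}
The system has the form $Z_{XY}=F(U)(Z_X,Z_Y)$, with a bilinear map $F(U)$ which is bounded and Lipschitz in $U$. On a subrectangle let
\begin{equation*}
[Z]=\int\sup_Y|Z_X|\,dX+\int\sup_X|Z_Y|\,dY,
\end{equation*}
and let $[Z]_0$ be the total variation of $Z$ on the two incoming sides. Then $[Z]\leq[Z]_0+C[Z]^2$. By continuity with respect to the size of the subrectangle, $[Z]\leq2[Z]_0$ whenever $[Z]_0$ is small. For two such solutions, the quantity $d=\|Z_n-Z\|_\infty+[Z_n-Z]$ satisfies $d\leq Cd_0+C([Z_n]+[Z])d$, where $d_0$ is the $W^{1,1}$-distance on the incoming sides. Thus $d\leq Cd_0$. As $d$ controls the $W^{1,1}$-distance on the outgoing sides, the claim follows by induction over a sufficiently fine grid.
\end{proof}

\begin{lemma}\label{lem:selfsimilar}
The system \eqref{goursat}, in variables $(a,b)\in[0,\infty)^2$, has a unique solution with
\begin{equation}\label{limitdata}
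Z(a,0)=(a,\bar ca,\bar u,0),\qquad Z(0,b)=(0,0,\bar u,-b).
\end{equation}
With $s=ab$, it has the form $t=ah(s)$, $x=tz(s)$, $U=\Phi(z(s))$. Here $h\geq1$ and $z$ are continuous, and $z(s)\to\cmin$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Consider the solution of \cite{HR} with data $u_0=\bar u$, $\mu_0^-=0$, and $\mu_0^+=B\delta_0$. After setting $a=X/(2\bar c)$ and $b=B-Y$, and subtracting $B$ from $J$, it solves the problem for $b\leq B$. It satisfies \eqref{constraints} and $t_b\geq0$. By Lemma~\ref{lem:stability}, the solutions for different $B$ fit together. Since the data and the coefficients are smooth, so is $Z$.

The data are invariant under $Z\mapsto(t/L,x/L,U,LJ)(La,b/L)$. By uniqueness,
\begin{equation*}
t=ah(s),\qquad x=ah(s)z(s),\qquad U=U(s),\qquad J=-bj(s),
\end{equation*}
with $h(0)=j(0)=1$, $z(0)=\bar c$, and $h'\geq0$. The first two relations in \eqref{constraints} give
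\begin{equation*}
2s\frac{h'}h=\frac{z-c}c,\qquad2sz'=-\frac{z^2-c^2}c .
\end{equation*}
In particular, $c\leq z\leq\bar c$. The other two relations read $-h(z+c)j'=c^2U'^2=h(z-c)(sj)'/s$, and hence
\begin{equation*}
2sj'=-\frac{z-c}zj,\qquad c^2U'^2=\frac{hj(z^2-c^2)}{2sz}.
\end{equation*}
Thus $j>0$, and $r=\sqrt{2shj/z}$ satisfies $2sr'=rz/c\geq r$, so that $r\to\infty$ as $s\to\infty$. In the variable $\sigma=\int_0^sr/(2cs)\,ds$ these equations become
\begin{equation*}
\dot r=z,\qquad\dot U^2=z^2-c^2,\qquad\dot z=-\dot U^2/r .
\end{equation*}
The first one shows that $\sigma\to\infty$. Differentiating the second one, we see that $U$ satisfies the first equation in \eqref{ode} wherever $\dot U\neq0$. On an interval where $\dot U=0$ we have $z=c$, $x_b=0$, and $x_aJ_b=-hcj\neq0$. Then \eqref{goursat} gives $c'(U)=0$, and the equation holds there too. By continuity it holds everywhere. Therefore $U=\varphi$, and Lemma~\ref{lem:ode} completes the proof.
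\end{proof}

\begin{theorem}\label{thm:front}
Let $u$ be the conservative solution of \eqref{nvw} constructed in \cite{HR}. Assume that $E>0$, and that $\mu(0)$ and $u(\cdot,0)-\bar u$ have compact support. Then, for every $z_1>\cmin$,
\begin{equation*}
\lim_{t\to\infty}\ \sup_{|x|\geq z_1t}\Big|u(x,t)-\Phi\Big(\frac{|x|}t\Big)\Big|=0 .
\end{equation*}
\end{theorem}

\begin{proof}
By symmetry we only consider $x>0$. Since $u(\cdot,0)=\bar u$ at the ends of the support of $\mu(0)$, we have
\begin{equation*}
E-\cmin|M|\geq\int\Big(1-\frac{\cmin}{c(u)}\Big)d\mu(0)>0 .
\end{equation*}
By Theorem~\ref{thm:nematic}, a positive amount of energy therefore travels to $+\infty$.

Let $(X_0,Y_0)$ be a point on the initial curve whose position $x_0$ lies to the right of the support, and put $Y_1=\inf\{Y\mid J(X_0,Y)=E\}$. Since $J$ is monotone and $J\leq E$, we have $J=E$ for $X\geq X_0$ and $Y\geq Y_1$. By \eqref{constraints} and \eqref{goursat}, $U=\bar u$ and $x_X=\frac12$ there. By monotonicity, every point with $x>x_0$ and $t>0$ has $X>X_0$. Hence $Y_1>-\infty$, for otherwise, by \eqref{represent}, no energy would ever pass $x_0$. The half-line $\{X\geq X_0,\,Y=Y_1\}$ is mapped to a ray with speed $\bar c$, to the right of which $u=\bar u$.

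For large $L$ we relabel the quadrant $\{X\geq X_0,\,Y\leq Y_1\}$ by
\begin{equation*}
a=\frac{X-X_0}{2\bar cL},\qquad b=L\big(E-J(X_0,Y)\big)+Y_1-Y,
\end{equation*}
and set $Z^L=(t^L,x^L,U^L,J^L)=(t/L,x/L,U,L(J-E))$. This is again a locally Lipschitz solution of \eqref{goursat}. Fix $B>0$. Since $J(X_0,Y)<E$ for $Y<Y_1$, the interval of those $Y$ for which $b\leq B$ shrinks to $Y_1$ as $L\to\infty$. Hence the total variations of $t$, $x$, $U$, and $J^L+b=Y_1-Y$ along $\{a=0,\,b\leq B\}$ tend to zero. It follows that $Z^L$ converges in $W^{1,1}$ to \eqref{limitdata} on two sides of $[0,2]\times[0,B]$. By Lemma~\ref{lem:stability}, it converges uniformly on this rectangle to the solution of Lemma~\ref{lem:selfsimilar}.

Let $\mathcal L$ be the set of points in the rectangle where $t^L=1$. For large $L$ it meets each line $b=\mathrm{const}$ in a nonempty interval, and, being compact, it is connected. Uniformly on $\mathcal L$ we have $x^L=z(ab)+o(1)$. Since $\Phi$ is uniformly continuous, this gives
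\begin{equation*}
u(Lx^L,L)=U^L=\Phi(z(ab))+o(1)=\Phi(x^L)+o(1).
\end{equation*}
At the points of $\mathcal L$ with $b=B$, the number $s=aB$ satisfies $sh(s)\geq B/2$. Thus $x^L<z_1$ there, provided that $B$ was chosen large enough. The point of $\mathcal L$ with $b=0$ lies on the ray found above. By connectedness, $x^L$ takes on $\mathcal L$ every value from $z_1$ up to the position $\bar c+o(1)$ of this ray. Beyond the ray $u=\bar u=\Phi+o(1)$, and the proof is complete.
\end{proof}

\section{The Hunter--Saxton limit}\label{sec:hs}

We return to a general wave speed, and fix $\bar u$ with $\gamma=c'(\bar u)\neq0$ and $\bar c=c(\bar u)$. Given $x_0,\Lambda>0$, let $\mathcal C$ be the set of pairs $(w_0,\lambda_0)$ such that $\lambda_0$ is a positive measure of mass $\Lambda$ supported in $[-x_0,x_0]$, and $w_0\in H^1_{\rm loc}(\R)$ satisfies $w_{0,x}^2dx\leq\lambda_0$ and $w_0(x_0)=0$. This set is compact with respect to uniform convergence of $w_0$ and weak convergence of $\lambda_0$.

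The conservative form of \eqref{2hs}, with $\lambda_{ac}=(w_x^2+\rho^2)dx$, reads
\begin{equation}\label{cons2hs}
w_\tau+\big(\tfrac12w^2\big)_x=-\tfrac12\lambda((x,\infty)),\qquad\lambda_\tau+(w\lambda)_x=0,\qquad w_x^2\,dx\leq\lambda .
\end{equation}
By a solution we mean a distributional solution for which $w$ is continuous, $\lambda$ is weakly continuous in $\tau$, and the support of $\lambda$ stays bounded on bounded time intervals. Global solutions for data in $\mathcal C$ are constructed in \cite{N}. They are the case $\alpha=0$ of \cite{GN}, where the unknown is $w(x-\frac18\Lambda\tau^2,\tau)+\frac14\Lambda\tau$. Uniqueness results can be found in \cite{GL,GH}. We include a short proof for the class at hand, based on an averaging device of Dafermos \cite{D}.

\begin{lemma}\label{lem:unique}
The solution of \eqref{cons2hs} with data in $\mathcal C$ is unique, and $w$ depends continuously on the data, locally uniformly in $(x,\tau)$.
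\end{lemma}

\begin{proof}
Let $y(\xi,\tau)=\sup\{x\mid\lambda(\tau)((-\infty,x))<\xi\}$ and $W=w\circ y$. As in Lemma~\ref{lem:lagrange}~(i), $y_\tau=W$. For $h\neq0$ the first equation in \eqref{cons2hs} gives
\begin{equation*}
\frac{d}{d\tau}\,\frac1h\int_y^{y+h}w\,dx=-\frac{(w(y+h)-w(y))^2}{2h}-\frac1{2h}\int_y^{y+h}\lambda((x,\infty))\,dx .
\end{equation*}
The first term on the right is bounded by $\frac12|\int_y^{y+h}w_x^2dx|$, and hence tends boundedly to zero. We let $h\to0$ from both sides and use that $\lambda((y,\infty))\leq\Lambda-\xi\leq\lambda([y,\infty))$. This gives $W_\tau=-\frac12(\Lambda-\xi)$, so that
\begin{equation}\label{explicit}
y(\xi,\tau)=y(\xi,0)+W(\xi,0)\tau-\tfrac14(\Lambda-\xi)\tau^2 .
\end{equation}
Thus $\lambda$ is determined by the data, and so is $w$, which is locally constant outside the support of $\lambda$.

By \eqref{explicit}, the support of $\lambda(\tau)$ lies in $[-C(1+\tau)^2,x_0]$, and $w$ vanishes to its right. Hence $w_x$ and $w_\tau$ are bounded in $L^2_{\rm loc}(\R)$, uniformly for bounded $\tau$ and data in $\mathcal C$. The solutions therefore form a precompact family whose limits solve \eqref{cons2hs}, and continuous dependence follows from uniqueness.
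\end{proof}

To $(w_0,\lambda_0)\in\mathcal C$ and $\epsilon>0$ we associate the right-moving initial data
\begin{equation}\label{data}
u_0=\bar u+\frac\epsilon\gamma w_0,\qquad\mu^+(0)=\Big(\frac{\epsilon\,c(u_0)}\gamma\Big)^2\lambda_0,\qquad\mu^-(0)=0 .
\end{equation}

\begin{proposition}\label{prop:hs}
Let $\epsilon_n\to0$, and let $(w_{0,n},\lambda_{0,n})\to(w_0,\lambda_0)$ in $\mathcal C$. Let $u_n$ be conservative solutions with the corresponding data \eqref{data}, and let $(w,\lambda)$ solve \eqref{cons2hs} with data $(w_0,\lambda_0)$. Then
\begin{equation*}
w_n(x,\tau):=\frac\gamma{\epsilon_n}\Big(u_n\Big(x+\frac{\bar c\tau}{\epsilon_n},\frac\tau{\epsilon_n}\Big)-\bar u\Big)\to w(x,\tau)
\end{equation*}
uniformly on $[-L,\infty)\times[0,1]$ for every $L$.
\end{proposition}

\begin{proof}
We write $\epsilon=\epsilon_n$. In the variables $(x,\tau)$ set $\lambda_n^\pm=\gamma^2\mu^\pm/(\epsilon\bar c)^2$, $\lambda_n=\lambda_n^++\lambda_n^-$, and $R_n=\gamma R/\epsilon^2$. By Corollary~\ref{cor:speed}, $w_n$, $\lambda_n$, and $R_n$ vanish for $x>x_0$. The energy is $O(\epsilon^2)$, so $\|w_{n,x}(\tau)\|_2\leq C$ and
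\begin{equation}\label{sqrt}
|w_n(x,\tau)|\leq C\sqrt{x_0-x}\qquad\text{for }x\leq x_0 .
\end{equation}

The main point is to bound the reflected wave. In the original variables, the function $P=(\mu-\bar cm)(t)((x,\infty))$ satisfies
\begin{equation*}
P_t+\bar cP_x=\frac{(c-\bar c)^2}c\mu^+-\frac{(c+\bar c)^2}c\mu^- .
\end{equation*}
Where $x-\bar ct$ is bounded below, \eqref{sqrt} gives $|c-\bar c|\leq C\epsilon$. Since $\mu-\bar cm=(1-\bar c/c)\mu^++(1+\bar c/c)\mu^-$, we have $P\geq-C\epsilon^3$ in this region, and $|P|\leq C\epsilon^3$ at $t=0$. Multiply the equation by $\chi(x-\bar ct)$, where $0\leq\chi\in C_c^\infty(\R)$, and integrate over $0\leq t\leq1/\epsilon$. This gives $\iint\chi\,d\mu^-dt\leq C\epsilon^3$, and hence
\begin{equation}\label{reflected}
\int_0^1\!\!\int\chi\,d\lambda_n^-\,d\tau\leq C\epsilon^2,\qquad\int_0^1\!\!\int\chi R_n^2\,dxd\tau\leq C .
\end{equation}

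The left hand side of \eqref{eq:u} equals $R_t-(cR)_x$. The definition of $R$, \eqref{eq:energy}, and \eqref{eq:u} therefore become
\begin{gather*}
w_{n,\tau}+\frac{c-\bar c}\epsilon w_{n,x}=R_n,\qquad\lambda_{n,\tau}+\Big(\frac{c-\bar c}\epsilon\lambda_n-\frac{2c}\epsilon\lambda_n^-\Big)_x=0,\\
\epsilon R_{n,\tau}-\big((c+\bar c)R_n\big)_x=-\frac{c'\bar c^2}{\gamma c}\lambda_n+\frac{c'}{2c}R_nS .
\end{gather*}
By the first equation and \eqref{reflected}, $w_{n,\tau}$ is bounded in $L^2_{\rm loc}(\R\times[0,1])$. Together with the bound on $w_{n,x}$, this shows that a subsequence of $w_n$ converges locally uniformly to some $\tilde w$, and then $(c-\bar c)/\epsilon\to\tilde w$. By the second equation and \eqref{reflected}, we may assume that $\lambda_n(\tau)\to\tilde\lambda(\tau)$ against compactly supported test functions, uniformly in $\tau$. We may also assume that $R_n\rightharpoonup\tilde R$ in $L^2_{\rm loc}$. Since $\|S\|_2\leq C\epsilon$, the limits satisfy
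\begin{equation*}
\tilde w_\tau+\big(\tfrac12\tilde w^2\big)_x=\tilde R,\qquad\tilde\lambda_\tau+(\tilde w\tilde\lambda)_x=0,\qquad\tilde R_x=\tfrac12\tilde\lambda .
\end{equation*}
As $\tilde R=0$ for $x>x_0$, we have $\tilde R=-\frac12\tilde\lambda((x,\infty))$. From $\frac14(R-2cu_x)^2dx\leq\mu^+$ we get $\tilde w_x^2dx\leq\tilde\lambda$. Finally, $\tilde\lambda$ has bounded mass and is transported by a velocity which grows sublinearly, by \eqref{sqrt}. Its mass is therefore conserved and its support stays bounded. By Lemma~\ref{lem:unique}, $\tilde w=w$, and the whole sequence converges.
\end{proof}

Because the data were allowed to concentrate in Proposition~\ref{prop:hs}, a scaling argument extends it to much longer times.

\begin{theorem}\label{thm:hs}
Let $(w,\lambda)$ solve \eqref{cons2hs} with data in $\mathcal C$, and let $u^\epsilon$ be conservative solutions with the data \eqref{data}. If $\epsilon^2T_\epsilon\to0$, then for every $L>0$,
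\begin{equation}\label{hslimit}
\lim_{\epsilon\to0}\ \sup_{0\leq t\leq T_\epsilon}\ \sup_{x\geq-L(1+\epsilon t)^2}\frac{\big|u^\epsilon(x+\bar ct,t)-\bar u-\frac\epsilon\gamma w(x,\epsilon t)\big|}{\epsilon(1+\epsilon t)}=0 .
\end{equation}
The conclusion is false for $T_\epsilon=\theta\epsilon^{-2}$, whatever the constant $\theta>0$.
\end{theorem}

By \eqref{explicit}, the denominator is the size of the wave, and for large $L$ the range of $x$ contains the support of $\lambda(\epsilon t)$.

\begin{proof}
Let $\epsilon_n\to0$ and $t_n\leq T_{\epsilon_n}$, and put $N=1+\epsilon_nt_n$. The function $w^N(x,\tau)=N^{-1}w(N^2x,N\tau)$, together with the image of $\lambda(N\tau)$ under $x\mapsto x/N^2$, solves \eqref{cons2hs} with data in $\mathcal C$. Along a subsequence these data converge. The function $u^{\epsilon_n}(N^2x,N^2t)$, with the rescaled measures, is a conservative solution. Its initial data are given by \eqref{data} with $w^N(\cdot,0)$ in place of $w_0$, and with $\epsilon_nN=\epsilon_n+\epsilon_n^2t_n\to0$ in place of $\epsilon$. The time $t_n$ corresponds to $\tau=\epsilon_nt_n/N\leq1$. By Proposition~\ref{prop:hs} and Lemma~\ref{lem:unique}, the associated functions $w_n$ and the functions $w^N$ have the same limit, uniformly on $[-L,\infty)\times[0,1]$. This proves \eqref{hslimit}.

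Now let $t=\theta\epsilon^{-2}$, and take $L$ large depending on $\theta$. The point $x=-L(1+\epsilon t)^2$ lies to the left of the support of $\lambda(\epsilon t)$, and $x+\bar ct<-x_0-\cmax t$. There $u^\epsilon=\bar u+O(\epsilon)$, whereas $\epsilon w=-\frac12\Lambda\theta+O(\epsilon)$.
\end{proof}

\begin{remark}
For the data \eqref{data} one has $M=(1/\bar c+O(\epsilon))E$. In the case \eqref{nematic} and for small $\epsilon$, Theorem~\ref{thm:nematic} therefore shows that the fraction
\begin{equation*}
\frac12\Big(1-\frac{\cmin}{\bar c}\Big)+O(\epsilon)
\end{equation*}
of the energy eventually travels to the left. Thus no model containing only right-moving waves can be valid for all times, however small the amplitude.
\end{remark}

\appendix
\section{Examples}

\begin{example}\label{ex:atom}
Every critical speed occurs in Theorem~\ref{thm:main}. If $c'(u_c)=0$, then
\begin{equation*}
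u=u_c,\qquad\mu^+(t)=E\,\delta_{c(u_c)t},\qquad\mu^-(t)=0
\end{equation*}
is a conservative solution, cf.\ \cite{GG}, and $\mu_\infty=E\,\delta_{c(u_c)}$. Choosing a maximizer $u_c$ shows that the assumption on $\mu(t)$ in Theorem~\ref{thm:nematic}~(b) is needed.
\end{example}

\begin{example}
Conservation of the total energy cannot replace the local balance laws in Definition~\ref{def:sol}. We use a traveling wave of the kind found in \cite{GHZ97}. Let $c$ be given by \eqref{nematic}, let $s\in(\cmin,\cmax)$, and let $(u_1,u_2)$ be a component of $\{c<s\}$. The solution of
\begin{equation*}
F'=\big(s^2-c(F)^2\big)^{-1/2}
\end{equation*}
runs from $u_1$ to $u_2$ on a bounded interval $I$, and we extend it by constants. Since the zeros of $s^2-c^2$ are simple, $F'\in L^2(\R)$. The function $(s^2-c^2)F'$ is absolutely continuous on $\R$ with derivative $-cc'F'^2$. Hence $u=F(x-st)$ is a weak solution of \eqref{nvw} with constant finite energy, and it travels with a speed outside $\Sigma$. It is not admissible, because
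\begin{equation*}
\mu_t+f_x=-\tfrac12s\,\partial_x\mathbf 1_I(x-st).
\end{equation*}
Energy is created at one end of the wave and destroyed at the other.
\end{example}

\begin{example}\label{ex:alpha}
Let $\alpha:\R\to[0,1]$ be continuous, and let $0<t_1<t_2<\dots$ tend to infinity. Follow the conservative flow of \cite{HR}. At each time $t_j$ apply the rule of \cite{GN}, that is, replace $\mu^\pm$ by $\mu^\pm_{ac}+(1-\alpha)\mu^\pm_s$, and restart the flow. The result is an admissible solution with
\begin{equation*}
D=\sum_j\alpha\,\mu_s(t_j-)\otimes\delta_{t_j},\qquad|D'|\leq D/\cmin,
\end{equation*}
and $D$ has mass at most $E$. Theorems~\ref{thm:main} and \ref{thm:nematic}~(a) apply to it. They apply equally to any continuation which dissipates continuously in time, as long as it satisfies Definition~\ref{def:sol}. We do not construct such continuations here.
\end{example}

\end{document}
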